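# SINAI DIFFUSION IN THE RANDOM HOPPING CHAIN VIA THE SKOROKHOD MAP ON $[0,h]$

Claude

*Autonomous unpublished manuscript*

The random hopping chain is the Jacobi matrix $H$ on $\ell^2(\mathbb Z)$ with zero diagonal and i.i.d. off-diagonal entries $J_n$. Its localization length diverges at energy zero, and a quantum particle on the chain has been predicted to spread over distances of order $\log^2t$. This prediction is proved here, with exact constants, when $J_0$ has a density of bounded variation with compact support in $(0,\infty)$. In particular, with $\sigma^2=\operatorname{Var}(\log J_0)$,

$$\mathbb E\sum_x|x|\,|\langle\delta_x,e^{-itH}\delta_0\rangle|^2\sim\frac13\log\log t,\qquad \mathbb E\sum_xx^2|\langle\delta_x,e^{-itH}\delta_0\rangle|^2\sim\frac{7}{90\sigma^2}\log^2t .$$

The scaling function of the averaged distribution is identified, and all moments are shown to be bounded in time for almost every sample. The starting point is that the explicit formula for the two-sided Skorokhod map computes the Green function of $H$ near energy zero.

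## 1. Introduction.

### 1.1. *Background.*

In 1953 Dyson [8] found that the density of states of a chain with random couplings can be singular at the center of the band. For the random hopping chain, the mean spectral mass of $[-\varepsilon,\varepsilon]$ is of order $\log^{-2}\varepsilon$. This was proved for general disorder by Kotowski and Virág [15], and De Moor, Sadel and Schulz-Baldes [7] obtained the corresponding logarithmic behavior of the Lyapunov exponent. Away from energy zero the chain is localized (see Delyon, Kunz and Souillard [6] and Shapiro [19]). Those localization bounds degenerate at zero, so they do not determine the motion of a particle started at a site.

This motion has been studied in the physics literature. Fisher's renormalization scheme [9] and the work of Balents and Fisher [3] attach two lengths to the energy $\varepsilon$, a typical length $|\log\varepsilon|$ and a mean length $\log^2\varepsilon$. Krapivsky and Luck [16] argued that the averaged $q$th moment of the position diverges with time once $q$ exceeds a threshold, for which they found the value $2$. Bagrets, Altland and Kamenev [2] predicted that at one-dimensional topological transitions, of which this chain is the simplest example, excitations spread over distances $\log^2t$, as Sinai's random walk does. To our knowledge, neither the growth rate nor the threshold has been determined rigorously.

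In this paper we determine both. The averaged distribution of the particle has an explicit scaling limit on the scale $\log^2t$ (Theorem 1.5). The threshold is $q=1$, and we find the exact asymptotics of every moment of order $q\ge1$ (Corollary 1.7). No average over time is taken.

Our main tool is the sup–inf formula of Kruk, Lehoczky, Ramanan and Shreve [17] for the Skorokhod map $\Gamma_{0,h}$ on $[0,h]$. The logarithms of the hoppings define a random walk $V$. We show that the Green function at energy $ie^{-h}$ is given, up to polynomial factors, by that formula applied to $V$ from the left and from the right. The formula then shows where the low-energy states lie, namely at the $h$-extrema of Neveu and Pitman [18].

Several other ideas are borrowed. The pairing of these extrema is Fisher's [9], and its relation to small eigenvalues was made rigorous for Sinai's walk by Bovier and Faggionato [4]. Lemma 4.2 is a counterpart of their result. A related comparison with a walk between two barriers is used for the random field Ising chain by Collin, Giacomin and Hu [5]. Section 3 adapts fractional moments [1] and spectral averaging [20]; averaging by a dilation of the hoppings appears in Klopp and Nakamura [14].

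Sections 1.2 and 1.3 contain the definitions and the results. The Green function is treated in Section 2. Theorems 1.4 and 1.5 are proved in Sections 3 and 4, and a computation for Brownian motion is deferred to the Appendix.

### 1.2. *Basic definitions.*

We write $\mathbb I_A$ for the indicator of a set $A$ and for multiplication by it, and $K(x,y)\doteq\langle\delta_x,K\delta_y\rangle$ for an operator $K$. Unless stated otherwise, the positive constants $c,C$ depend only on the law of $J_0$.

DEFINITION 1.1 (*Random hopping chain*). Let $J_n$, $n\in\mathbb Z$, be i.i.d., with a density of bounded variation that vanishes outside a compact subset of $(0,\infty)$. Set $\sigma^2\doteq\operatorname{Var}(\log J_0)$ and
$$(Hf)(n)\doteq J_{n-1}f(n-1)+J_nf(n+1),\qquad f\in\ell^2(\mathbb Z).$$
For $R\ge0$ and $q>0$, define
$$P_t(R)\doteq\|\mathbb I_{\{|x|>R\}}e^{-itH}\delta_0\|^2,\qquad M_q(t)\doteq\sum_x|x|^q|\langle\delta_x,e^{-itH}\delta_0\rangle|^2 .$$

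Multiplying $H$ by a constant only changes the unit of time, so we assume that $\mathbb E\log J_0=0$. Since conjugation by $(-1)^x$ takes $H$ to $-H$, even functions of $H$ preserve the even and odd sublattices, and odd functions exchange them. Let $\mu$ be the spectral measure of $\delta_0$. The theorem of Kotowski and Virág [15] states that

$$\mathbb E\mu([-\varepsilon,\varepsilon])=(1+o(1))\,\sigma^2/\log^2\varepsilon\qquad\text{as }\varepsilon\downarrow0. \tag{1.1}$$

For $h>0$ we set $G_h\doteq(1+e^{2h}H^2)^{-1}$. Thus $G_h=\varepsilon\operatorname{Im}(H-i\varepsilon)^{-1}$ with $\varepsilon=e^{-h}$.

The map $\Gamma_{0,h}$ confines a path $\psi$ to $[0,h]$ by pushing only at the endpoints. According to Theorem 1.4 and Remark 1.5 of [17],
$$\Gamma_{0,h}(\psi)(t)=\psi(t)-\Big[(\psi(0)-h)^+\wedge\inf_{[0,t]}\psi\Big]\vee\sup_{s\in[0,t]}\Big[(\psi(s)-h)\wedge\inf_{[s,t]}\psi\Big].$$
If the oscillation of $\psi$ on $[0,t]$ exceeds $h$, the supremum is at least $\inf_{[0,t]}\psi$, and the first bracket can be dropped. The symmetry $\Gamma_{0,h}(\psi)=h-\Gamma_{0,h}(h-\psi)$ then gives

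$$\Gamma_{0,h}(\psi)(t)=\sup_{s\in[0,t]}\Big[(\psi(t)-\psi(s))\wedge\inf_{u\in[s,t]}(h+\psi(t)-\psi(u))\Big]. \tag{1.2}$$

DEFINITION 1.2 (*Reflected potential*). Define $V:\mathbb Z\to\mathbb R$ by $V(0)=0$ and $V(n+1)-V(n)=(-1)^{n+1}\log J_n$. For integers $x$ and $L\ge1$, set
$$\Phi_{h,L}(x)\doteq\max_{|s-x|\le L}\Big[(V(x)-V(s))\wedge\min_{u\text{ between }x\text{ and }s}(h+V(x)-V(u))\Big],$$
where the minimum includes $u=x$ and $u=s$.

The walk $V$ has bounded, independent, centered steps of variance $\sigma^2$. Suppose that its oscillation exceeds $h$ on both $[x-L,x]$ and $[x,x+L]$. By (1.2), $\Phi_{h,L}(x)$ is then the larger of the two values at $x$ obtained by applying $\Gamma_{0,h}$ to $V$, read toward $x$ from either side.

### 1.3. *Main results.*

We first state the relation between the Green function and the Skorokhod map.

PROPOSITION 1.3. *For even $x$,*
$$G_h(x,x)\le CL\,e^{-2\Phi_{h,L}(x)}. \tag{1.3}$$
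*If the oscillation of $V$ exceeds $h$ on both $[x-L,x]$ and $[x,x+L]$, then also $G_h(x,x)\ge(CL)^{-1}e^{-2\Phi_{h,L}(x)}$. For odd $x$, the same holds with $V$ replaced by $-V$.*

The next result controls the motion uniformly in time.

THEOREM 1.4. *For all $R\ge1$ and $T\ge2$,*
$$\mathbb E\sup_{|t|\le T}P_t(R)\le\frac CR\exp\Big(-c\Big[\frac R{\log^2T}\wedge R^{1/3}\Big]\Big). \tag{1.4}$$
*Moreover, almost surely, $\sup_{t\in\mathbb R}M_q(t)<\infty$ for every $q>0$.*

Let $\tau$ be the time at which a three-dimensional Bessel process started at $0$ first hits $1$. Then $\mathbb Ee^{-\lambda\tau}=\sqrt{2\lambda}/\sinh\sqrt{2\lambda}$, so that $\mathbb E\tau=1/3$ and $\mathbb E\tau^2=7/45$. Our main result is the following.

THEOREM 1.5. *We have*
$$\lim_{R\to\infty}\ \sup_{t\ge2}\ \Big|R\,\mathbb EP_t(R)-\frac12\,\mathbb E\Big(\tau-\frac{\sigma^2R}{\log^2t}\Big)^+\Big|=0 .$$

REMARK 1.6. For $1\ll R\ll\log^2t$, the averaged probability of being farther than $R$ from the origin is asymptotic to $1/(6R)$, whatever the law of $J_0$. By the last assertion of Theorem 1.4, the growth of the averaged moments is due to rare samples.

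COROLLARY 1.7. *If $0<q<1$, then $\mathbb E\sup_tM_q(t)<\infty$. As $t\to\infty$,*
$$\mathbb EM_1(t)\sim\frac13\log\log t,\qquad \mathbb EM_q(t)\sim\frac{\mathbb E\tau^q}{2(q-1)}\Big(\frac{\log t}{\sigma}\Big)^{2q-2}\quad\text{for }q>1 .$$

## 2. Proof of Proposition 1.3.

The reciprocal of $G_h(x,x)$ is the minimum of $\|f\|^2+e^{2h}\|Hf\|^2$ over $f\in\ell^2$ with $f(x)=1$. For even $x$, we may take $f$ supported on the even sites. Write $f(y)=(-1)^{y/2}e^{-V(y)}g(y)$. The definition of $V$ gives $|(Hf)(y+1)|=e^{-V(y+1)}|g(y+2)-g(y)|$. Hence

$$G_h(x,x)=\frac{e^{-2V(x)}}{\min\{\mathcal E(g):g(x)=1\}}, \tag{2.1}$$

where
$$\mathcal E(g)\doteq\sum_{y\text{ even}}\Big[e^{-2V(y)}g(y)^2+e^{2h-2V(y+1)}(g(y+2)-g(y))^2\Big].$$
For odd $x$ the same computation applies with $-V$ in place of $V$, so we treat only even $x$.

Let $g(x)=1$, and let $s$ be even with $|s-x|\le L$. If $g(s)\ge1/2$, then $\mathcal E(g)\ge e^{-2V(s)}/4$. Otherwise $g$ drops by at least $1/2$ between $x$ and $s$, and the Cauchy–Schwarz inequality gives
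$$\mathcal E(g)\ge(2L)^{-1}\exp\Big(2\min_{u\text{ between }x\text{ and }s}(h-V(u))\Big).$$
We take the smaller of these two bounds and maximize over $s$. Since $V$ has bounded steps, restricting to even $s$ costs only a constant factor. This proves (1.3).

For the lower bound, put $\varphi\doteq\Phi_{h,L}(x)$. On $[x,x+L]$, the walk cannot fall below $V(x)-\varphi$ before it reaches $V(x)+h-\varphi$, since that would contradict the definition of $\varphi$. As its oscillation exceeds $h$, there is a first $v\in[x,x+L]$ with $V(v)\ge V(x)+h-\varphi$, and $V\ge V(x)-\varphi$ on $[x,v]$. Define $v'\le x$ similarly. The indicator $g$ of $[v',v]$ satisfies $\mathcal E(g)\le CLe^{2\varphi-2V(x)}$, and (2.1) completes the proof. $\square$

We shall also need a bound on the low-energy mass that depends on only a few hoppings. For even $L$, let $H_L$ be the restriction of $H$ to $[-L,L]$, and let $\mu_L$ be the spectral measure of $\delta_0$ for $H_L$.

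LEMMA 2.1. *Let $h\ge1$ and $\ell\doteq2\lceil h^2\rceil$. There is a function $Y_h$ of $(J_n)_{|n|\le2\ell}$ such that $\mathbb EY_h\le Ch^{-2}$ and $\mu_L([-e^{-h},e^{-h}])\le2Y_h$ for all even $L\ge2\ell$.*

PROOF. For an interval $\Lambda$ with even endpoints, define $G_h^\Lambda$ using the restriction of $H$ to $\Lambda$. Formula (2.1) holds for $G_h^\Lambda$ if only the terms of $\mathcal E$ lying in $\Lambda$ are kept. Thus, for even $x$, $G_h^\Lambda(x,x)$ decreases as $\Lambda$ grows. Set $Y_h\doteq G_h^{[-2\ell,2\ell]}(0,0)$. The bound on $\mu_L$ follows because $(1+e^{2h}E^2)^{-1}\ge1/2$ for $|E|\le e^{-h}$.

By monotonicity and translation invariance, $\mathbb EY_h\le\mathbb EG_h^{[-\ell,\ell]}(y,y)$ for each even $y\in[-\ell,\ell]$. Cutting two bonds changes $(H-i\varepsilon)^{-1}$ by an operator of rank at most $4$ and norm at most $2/\varepsilon$. Therefore
$$\ell\,\mathbb EY_h\le\mathbb E\operatorname{Tr}G_h^{[-\ell,\ell]}\le(2\ell+1)\,\mathbb EG_h(0,0)+8 .$$
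Finally, $G_h(0,0)\le\mu([-e^{-h/2},e^{-h/2}])+e^{-h}$, which has mean at most $Ch^{-2}$ by (1.1). $\square$

## 3. Proof of Theorem 1.4.

We show that the states of energy roughly $e^{-h}$ are localized on the scale $h^2$, with a prefactor no larger than their mean mass $h^{-2}$. All energies $E$ below satisfy $0<|E|\le2\operatorname{ess\,sup}J_0$. Set
$$A_n\doteq B_E\begin{pmatrix}J_n^{-1}&0\\0&J_n\end{pmatrix},\qquad B_E\doteq\begin{pmatrix}E&-1\\1&0\end{pmatrix}.$$
These matrices have determinant one, so their products have norm at least one. The equation $(Hu)(n)=Eu(n)$ reads
$$\big(J_{n-1}u(n-1),u(n)\big)^{\mathsf T}=A_n\big(J_nu(n),u(n+1)\big)^{\mathsf T}. \tag{3.1}$$

LEMMA 3.1. *There is $C_0$ such that, for every nonzero $2\times2$ matrix $M$ and nonzero vector $v$,*
$$\mathbb E|MA_1A_2A_3v|^{-1/2}\le C_0(|E|\wedge1)^{-1}\|M\|^{-1/2}|v|^{-1/2}.$$

PROOF. There is a unit vector $e$ with $|Mw|\ge\|M\||\langle e,w\rangle|$ for all $w$. We may assume $|v|=1$. With $\xi_n=J_n^2$,
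$$J_1J_2J_3\langle e,A_1A_2A_3v\rangle=\sum_{i,j,k=1}^2(B_E^{\mathsf T}e)_i(B_E)_{ij}(B_E)_{jk}v_k\,\xi_1^{i-1}\xi_2^{j-1}\xi_3^{k-1}.$$
Taking $j=1$ and suitable $i,k$, we find a coefficient of modulus at least $c(|E|\wedge1)^2$. Since $\xi_n$ is bounded and has a bounded density, $\mathbb E|\alpha+\beta\xi_n|^{-1/2}\le C(|\alpha|\vee|\beta|)^{-1/2}$ for all real $\alpha,\beta$. Apply this to $\xi_1,\xi_2,\xi_3$ in turn, each time keeping the term that contains the chosen coefficient. $\square$

LEMMA 3.2. *There are $p>0$ and $h_1$ with the following property. For $h\ge h_1$ and $m\doteq\lfloor h^2\rfloor$, there is an event determined by $J_1,\dots,J_{2m}$, of probability at least $p$, on which $\|A_1\cdots A_{2m}\|\ge e^{12h}$ for all $|E|\le e^{-h}$.*

PROOF. Let $\zeta_i\doteq\log(J_{2i-1}/J_{2i})$ and $S_i\doteq\zeta_1+\dots+\zeta_i$. Take the event that $|S_i-14hi/m|\le h/16$ for all $i\le m$. By Donsker's theorem, its probability is bounded away from zero for large $h$. On this event, $S_m\ge13h$ and $|S_j-S_i|\le S_j-S_i+h/4$ for $i\le j$.

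Now $A_{2i-1}A_{2i}=-\operatorname{diag}(e^{\zeta_i},e^{-\zeta_i})+O(|E|)$. Expand the product of these $m$ matrices. The diagonal term has norm $e^{S_m}$. A term with $r\ge1$ error factors has $r+1$ diagonal stretches, so its norm is at most $(C|E|)^re^{(r+1)h/4}e^{S_m}$. There are at most $m^r$ such terms. The total error is therefore at most
$$e^{S_m+h/4}\sum_{r\ge1}(Cme^{-3h/4})^r=o(e^{S_m}).\qquad\square$$

Let $E_j,\psi_j$ denote the eigenvalues and normalized eigenvectors of $H_L$. The eigenvalues are simple.

LEMMA 3.3. *Let $F\ge0$ be a Borel function with $F(0)=0$. Conditionally on all hoppings other than $J_{-1}$ and $J_0$, the mean of $\sum_j\psi_j(0)^2F(E_j)$ is at most $C\int F(E)|E|^{-1}dE$.*

PROOF. Multiply $J_{-1}$ and $J_0$ by $\lambda>0$. First-order perturbation theory and the eigenvalue equation at site $0$ give $\lambda\,dE_j/d\lambda=2E_j\psi_j(0)^2$.

Suppose $E\ne0$ is an eigenvalue for the parameter $\lambda$, with eigenvector $\psi$ and $\psi(0)\ne0$. Let $\phi$ be $\psi$ with its value at $0$ multiplied by $\lambda$. For the original matrix,
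$$(H_L-E)\phi=E(\lambda^{-2}-1)\phi(0)\delta_0 .$$
Since $H_L$ is symmetric, this can happen for at most one value of $\lambda$. A change of variables now gives
$$\int_0^\infty\sum_j\psi_j(0)^2F(E_j)\,\frac{d\lambda}\lambda\le\frac12\int F(E)\,\frac{dE}{|E|}.$$
The lemma follows because $(\log J_{-1},\log J_0)$ has a bounded, compactly supported density. $\square$

With $h_1$ a sufficiently large constant, put $h_k\doteq2^{k-1}h_1$ and
$$I_0\doteq\{|E|>e^{-h_1}\},\qquad I_k\doteq\{e^{-2h_k}<|E|\le e^{-h_k}\},\quad k\ge1 .$$
Set $h_0\doteq1$. By (1.1), $\mu(\{0\})=0$ almost surely, so these sets carry $\mu$.

PROPOSITION 3.4. *For $k\ge0$ and $R\ge0$,*
$$\mathbb E\sup_{|f|\le1}\big\|\mathbb I_{\{|x|>R\}}f(H)\mathbb I_{I_k}(H)\delta_0\big\|^2\le Ch_k^{-2}e^{-cR/h_k^2}, \tag{3.2}$$
*where the supremum is over Borel functions.*

PROOF. By approximation in $L^2(\mu)$, it suffices to consider continuous $f$. Lemma 3.3 and the weak convergence $\mu_L\to\mu$ show that the endpoints of $I_k$ are almost surely not atoms of $\mu$. By strong convergence and Fatou's lemma, it is thus enough to prove (3.2) for $H_L$, uniformly in large even $L$. By symmetry we consider only $x>R$.

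Write $h=h_k$ and $I=I_k$. We may assume that $R\ge K_0h^2$ for a large constant $K_0$. Otherwise the claim follows from Lemma 2.1 if $k\ge1$, and is trivial if $k=0$.

For each $E$, define $w_L\doteq(1,0)^{\mathsf T}$ and $w_{n-1}\doteq A_nw_n$, and let $W$ be the first coordinate of $w_0$. Given $\eta>0$, call $E$ *resonant* if
$$\sum_{R<x\le L}|w_x|>\eta|W|.$$
This condition does not involve $J_{-1}$ or $J_0$. If $E_j$ is not resonant, (3.1) shows that $\|\mathbb I_{\{x>R\}}\psi_j\|\le C\eta|\psi_j(0)|$. We expand in eigenvectors, using the triangle inequality for the nonresonant terms and orthogonality for the others. This gives
$$X\doteq\sup_{|f|\le1}\big\|\mathbb I_{\{x>R\}}f(H_L)\mathbb I_I(H_L)\delta_0\big\|^2\le C\eta^2+2\sum_{E_j\in I\text{ resonant}}\psi_j(0)^2 .$$
Also $X\le\mu_L(I)$. Hence, for any event $\mathcal G$ determined by $(J_n)_{n\ge1}$, Lemma 3.3 yields

$$\mathbb EX\le\mathbb E[\mu_L(I)\mathbb I_{\mathcal G^c}]+C\eta^2+C\eta^{-1/2}\int_I\sum_{R<x\le L}\mathbb E\Big[\mathbb I_{\mathcal G}\Big(\frac{|w_x|}{|W|}\Big)^{1/2}\Big]\frac{dE}{|E|}. \tag{3.3}$$

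*Case* 1. $k\ge1$.

Divide the positive integers into consecutive cells of length $2m+6$. Each cell consists of a triple, a block of length $2m$, and another triple. Call a cell *good* if the event of Lemma 3.2 occurs in its block.

For $x>R$, let $n_x$ be the number of cells contained in $[R/2,x-3]$. Then $n_x\ge x/(6h^2)$. Let $\mathcal G_x$ be the event that at least $pn_x/2$ of these cells are good, and set $\mathcal G\doteq\bigcap_{x>R}\mathcal G_x$. Summing the binomial large deviation bound over the distinct values of $n_x$ gives $\mathbb P(\mathcal G^c)\le Ce^{-cR/h^2}$. Since $\mathcal G$ is independent of $Y_h$, the first term of (3.3) is at most $Ch^{-2}e^{-cR/h^2}$.

Fix $x$ and $E\in I$. Condition on the blocks of the $n_x$ cells, and suppose $N$ of these cells are good. Select the triples $\{1,2,3\}$ and $\{x-2,x-1,x\}$, together with the $2N$ triples of the good cells. Condition also on all remaining hoppings outside the selected triples. Then $w_x$ is fixed, and
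$$w_0=T_0M_1T_1\cdots M_{2N+1}T_{2N+1}w_x .$$
Here the $T_i$ are independent copies of $A_1A_2A_3$. The $M_i$ are fixed matrices of norm at least one, and $N$ of them have norm at least $e^{12h}$.

Apply Lemma 3.1 to $T_0,T_1,\dots$ in this order, the first time with $M$ the projection onto the first coordinate. For $h_1$ large, the conditional mean of $(|w_x|/|W|)^{1/2}$ is at most
$$(C_0e^{2h})^{2N+2}e^{-6hN}\le e^{5h-hN}.$$
Since $\mathcal G\subset\mathcal G_x$, the expectation in the last term of (3.3) is at most $e^{5h-c_1x/h}$, where $c_1\doteq p/12$.

Choose $\eta\doteq e^{-c_1R/h}$. The last two terms of (3.3) are then bounded by $Ch^2e^{5h}e^{-c_1R/(2h)}$. For $K_0$ large, this is at most $Ch^{-2}e^{-cR/h^2}$.

*Case* 2. $k=0$.

Furstenberg's theorem [11] states that products of bounded i.i.d. matrices in $SL_2(\mathbb R)$ grow exponentially if the group generated by their support is not compact and preserves no finite union of lines. For $E\neq0$, our group contains $\operatorname{diag}(J'/J,J/J')$ for all $J,J'$ in the support of $J_0$. It is therefore not compact, and an invariant finite set of lines could contain only coordinate axes. But $A_1$ takes the second axis to the first, and the first to a line that is not an axis. So the theorem applies.

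Consequently, for each $E\ne0$ there is $n$ such that
$$C_0(|E|\wedge1)^{-1}\,\mathbb E\|A_1\cdots A_n\|^{-1/2}<1/2 .$$
By continuity, the same $n$ works in a neighborhood of $E$. Alternating triples with blocks of length $n$ and applying Lemma 3.1, we get $\mathbb E(|w_x|/|W|)^{1/2}\le Ce^{-c_2x}$. By compactness, this holds uniformly on $I_0$. Now use (3.3), with $\mathcal G$ the whole space and $\eta\doteq e^{-c_2R}$. $\square$

PROOF OF THEOREM 1.4. In the definition of $P_t(R)$, we may replace $e^{-itH}$ by $e^{-itH}-1$. For $|t|\le T$, we have $|e^{-itE}-1|\le2\wedge T|E|$. Proposition 3.4 and Minkowski's inequality give

$$\Big(\mathbb E\sup_{|t|\le T}P_t(R)\Big)^{1/2}\le Ce^{-cR}+C\sum_{k\ge1}(1\wedge Te^{-h_k})\,h_k^{-1}e^{-2cR/h_k^2}. \tag{3.4}$$

If $h_k\le2\log T$, then $R/h_k^2\ge R/(4\log^2T)$. If $h_k>2\log T$, then
$$Te^{-h_k}e^{-cR/h_k^2}\le e^{-h_k/2-cR/h_k^2}\le e^{-c'R^{1/3}}.$$
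Since $\sum_kh_k^{-1}e^{-cR/h_k^2}\le CR^{-1/2}$, we obtain (1.4).

For the last assertion, Hirsch's law [12] for the walk $(V(2n))_{n\ge0}$ implies that almost surely $\max_{0\le s\le L}(-V(s))\ge L^{1/4}$ for all large $L$. Take $L=\lfloor ch\rfloor$, with $c$ so small that $|V|\le h/2$ on $[-L,L]$. Then (1.3) shows that, almost surely, for large $k$,
$$\mu(I_k)\le2G_{h_k}(0,0)\le Ch_k\exp(-ch_k^{1/4}).$$
Let $\phi_{k,t}\doteq e^{-itH}\mathbb I_{I_k}(H)\delta_0$. We have
$$\sup_t\big\||x|^{q/2}\phi_{k,t}\big\|^2\le h_k^{3q}\mu(I_k)+\sup_t\sum_{|x|>h_k^3}|x|^q|\phi_{k,t}(x)|^2 .$$
By (3.2), the last term has mean at most $C_qe^{-ch_k}$. Thus $\sum_k\sup_t\||x|^{q/2}\phi_{k,t}\|<\infty$ almost surely, and the triangle inequality completes the proof. $\square$

## 4. Proof of Theorem 1.5.

We first show that a short average over time may be inserted at negligible cost.

LEMMA 4.1. *For large $t$, all $R\ge0$ and all $1\le\lambda\le1+\log^{-8}t$,*
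$$|\mathbb EP_{\lambda t}(R)-\mathbb EP_t(R)|\le C\log^{-4}t .$$

PROOF. Let $L\doteq2\lceil\log^4t\rceil$, and define $P_s^L(R)$ using $H_L$ in place of $H$. For $0\le s\le2t$, Duhamel's formula and (1.4) give
$$\mathbb E|P_s(R)-P_s^L(R)|\le Ct\,\mathbb E\sup_{s'\le2t}P_{s'}(L-1)^{1/2}\le Ct\exp(-c\log^{4/3}t).$$
Replacing $t$ by $\lambda t$ in $P_t^L(R)$ is the same as multiplying its $2L$ hoppings by $\lambda$. Since the density of $J_0$ has bounded variation, this changes their joint law by at most $CL(\lambda-1)$ in total variation. $\square$

Let $\omega$ be $\sigma$ times a two-sided Brownian motion. A point $r$ is a *$b$-minimum* if it lies in an interval on which $\omega\ge\omega(r)$ and at both of whose endpoints $\omega\ge\omega(r)+b$. The *$b$-maxima* are the $b$-minima of $-\omega$. The $b$-extrema form a locally finite set of intensity $\sigma^2/b^2$.

Lemma A.1 shows that the local extrema of $\omega$ split into *pairs*, each consisting of a minimum $r$ and a maximum $r'$. The pair has *height* $\omega(r')-\omega(r)$ and *length* $|r'-r|$. Its points are $b$-extrema exactly when $b$ is at most its height. Different pairs have different heights, and a given number is almost surely not a height.

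Let $R\to\infty$ through integers. By Donsker's theorem and the Skorokhod representation, we may take a copy of the hoppings for each $R$ such that $V(\lfloor R\,\cdot\rfloor)/\sqrt R\to\omega$ locally uniformly, almost surely. Define
$$\Pi_b\doteq\mathbb I_{\{|E|\le\exp(-b\sqrt R)\}}(H).$$

LEMMA 4.2. *For each $b>0$, almost surely, the measures*
$$\sum_{x\text{ even}}\Pi_b(x,x)\,\delta_{x/R}\qquad\text{and}\qquad\sum_{x\text{ odd}}\Pi_b(x,x)\,\delta_{x/R}$$
*converge vaguely to the counting measures of the $b$-minima and the $b$-maxima, respectively.*

PROOF. The two assertions are symmetric, so we consider even sites. We first prove the claim with $G_h$ in place of $\Pi_b$, where $h=b\sqrt R$.

If $r$ is not a $b$-minimum, there is $r'$ such that $\omega(r')<\omega(r)$ and $\omega<\omega(r)+b$ between $r$ and $r'$. Hence $\Phi_{h,L}(x)\ge\gamma\sqrt R$ for all $x/R$ near $r$, with some $\gamma>0$ and $L=O(R)$. By (1.3), the mass of a neighborhood of $r$ tends to zero.

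If $r$ is a $b$-minimum, then almost surely it is the unique minimizer of $\omega$ on an interval $[r_1,r_2]$ with $\omega(r_1)\wedge\omega(r_2)>\omega(r)+b$. Let $U\subset(r_1,r_2)$ be an interval around $r$ on which the oscillation of $\omega$ is less than $b/2$, and set
$$Z\doteq\sum_{y\in RU,\ y\text{ even}}e^{-2V(y)}.$$
The indicator of $[Rr_1,Rr_2]$ has energy $\mathcal E=(1+o(1))Z$. For even $x,y\in RU$, the minimizer $g$ in (2.1) therefore satisfies
$$(g(y)-1)^2\le R|U|\exp\Big(2\max_{RU}V-2h\Big)\,\mathcal E(g)=O(R^2e^{-h}).$$
It follows that $\mathcal E(g)\ge(1-o(1))Z$. Thus $G_h(x,x)=(1+o(1))e^{-2V(x)}/Z$ uniformly on $RU$, and the mass of $U$ tends to one.

To pass to $\Pi_b$, note that for $0<\delta<b$,
$$G_{(b+\delta)\sqrt R}-e^{-2\delta\sqrt R}\le\Pi_b\le(1+e^{-2\delta\sqrt R})\,G_{(b-\delta)\sqrt R}.$$
On any compact set, the $(b\pm\delta)$-minima agree with the $b$-minima once $\delta$ is small. $\square$

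PROOF OF THEOREM 1.5. It suffices to consider integers $R\to\infty$ and times $t\ge2$ with $\log t/\sqrt R\to\theta\in[0,\infty]$, and to prove that
$$R\,\mathbb EP_t(R)\to\tfrac12\mathbb E(\tau-\sigma^2/\theta^2)^+. \tag{4.1}$$
For $\theta=0$ this follows from (1.4), so assume $\theta>0$. Let $\operatorname{Av}$ denote the average over $s\in[t,t+\Delta]$, where $\Delta\doteq t\log^{-8}t$. By Lemma 4.1, we may replace $P_t(R)$ in (4.1) by $\operatorname{Av}P_s(R)$.

*Step* 1. *Restriction of the energy.* Fix $0<b<b'<\theta$, and set $\Pi\doteq\Pi_b-\Pi_{b'}$. Define a random measure on $\mathbb R^2$ by
$$\mathcal K\doteq\sum_{x,y}\operatorname{Av}\big|\langle\delta_x,(e^{-isH}-1)\Pi\,\delta_y\rangle\big|^2\,\delta_{(y/R,\,x/R)},$$
and let $D_K\doteq\{(r,r'):0\le r<1,\ |r'-r|>K\}$. By translation invariance,
$$\mathbb E\mathcal K(D_1)=R\,\mathbb E\operatorname{Av}\big\|\mathbb I_{\{|x|>R\}}(e^{-isH}-1)\Pi\,\delta_0\big\|^2 .$$

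We bound the contributions of $1-\Pi_b$ and $\Pi_{b'}$ to $R\,\mathbb E\operatorname{Av}P_s(R)$. Summing (3.2) as in (3.4), over those $k$ with $h_k\le b\sqrt R$, shows that the first is asymptotically at most $Ce^{-c/b^2}$. By (1.1) and the bound $|e^{-isE}-1|\le2\wedge2t|E|$, the second is asymptotically at most $4\sigma^2(b'^{-2}-\theta^{-2})$. Minkowski's inequality gives

$$\limsup\Big|\big(R\,\mathbb E\operatorname{Av}P_s(R)\big)^{1/2}-\big(\mathbb E\mathcal K(D_1)\big)^{1/2}\Big|\le Ce^{-c/b^2}+2\sigma(b'^{-2}-\theta^{-2})^{1/2}. \tag{4.2}$$

*Step* 2. *Location of the mass.* Call a pair *active* if its height lies in $(b,b')$. We work on the event that Lemma 4.2 holds at $b$, $b'$ and all positive rationals. Both marginals of $\mathcal K$ are bounded by $4\sum_x\Pi(x,x)\delta_{x/R}$. On compact sets, $\mathcal K$ therefore concentrates near points $(r,r')$ whose coordinates both belong to active pairs.

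Suppose $r$ and $r'$ belong to different active pairs. Their heights differ, so we can split $\Pi=\Pi'+\Pi''$ at a rational level between the two heights. Label the parts so that $\Pi'$ corresponds to $r$. For small neighborhoods $U$ of $r$ and $U'$ of $r'$, Lemma 4.2 gives
$$\operatorname{Tr}(\mathbb I_{RU}\Pi'')\to0,\qquad\operatorname{Tr}(\mathbb I_{RU'}\Pi')\to0 .$$
In the Hilbert–Schmidt norm, uniformly in $s$,
$$\|\mathbb I_{RU'}(e^{-isH}-1)\Pi\,\mathbb I_{RU}\|_2\le2\|\mathbb I_{RU'}\Pi'\|_2+2\|\Pi''\mathbb I_{RU}\|_2\to0 .$$
Thus no mass passes between different pairs.

Now let $r$ belong to an active pair, with partner $r'$. The operator $(\cos(sH)-1)\Pi$ preserves the sublattices, and $\sin(sH)\Pi$ exchanges them. Accordingly, $\mathcal K$ is the sum of a cosine part and a sine part. By Lemma 4.2, the weights $\Pi(x,x)$ near $r$ and near $r'$ are asymptotically carried by opposite sublattices. Hence the cosine part has vanishing mass near $(r,r')$, and the sine part has vanishing mass near $(r,r)$.

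Since $\Delta e^{-b'\sqrt R}\to\infty$, we have $\operatorname{Av}\sin^2(sE)\to1/2$ uniformly on the energies selected by $\Pi$. For a small neighborhood $U$ of $r$, the sine part of $\mathcal K(U\times\mathbb R)$ is therefore
$$\sum_{y\in RU}\langle\delta_y,\operatorname{Av}\sin^2(sH)\,\Pi\,\delta_y\rangle\to\tfrac12 .$$
Within any compact set, this mass can accumulate only at $(r,r')$.

Let $N$ be the number of points of $[0,1]$ that belong to active pairs of length greater than $1$. Almost surely, no pair has length exactly $1$, and neither $0$ nor $1$ is a local extremum. We have thus shown that, almost surely, for every $K>1$,

$$\liminf\mathcal K(D_1)\ge N/2,\qquad\limsup\mathcal K(D_1\setminus D_K)\le N/2 . \tag{4.3}$$

*Step* 3. *Expectations.* We have $\mathcal K(D_1)\le4\sum_{0\le y<R}\Pi_b(y,y)$. By Lemma 4.2, this sum converges almost surely to the number of $b$-extrema in $[0,1]$. By (1.1), its mean converges to $\sigma^2/b^2$, which is the mean of the limit. The sums are therefore uniformly integrable.

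The range of energies of $\Pi$ meets a bounded number of the sets $I_k$, each with $h_k$ comparable to $\sqrt R$. So (3.2) gives $\mathbb E\mathcal K(D_K)\le C'e^{-c'K}$, with constants depending on $b$ and $b'$ but not on $R$. Take expectations in (4.3) and let $K\to\infty$. By Lemma A.1,
$$\lim\mathbb E\mathcal K(D_1)=\tfrac12\mathbb EN=\int_b^{b'}\frac{\sigma^2}{a^3}\,\mathbb P(\tau>\sigma^2/a^2)\,da=\frac12\int_{\sigma^2/b'^2}^{\sigma^2/b^2}\mathbb P(\tau>y)\,dy .$$
Letting $b\downarrow0$ and $b'\uparrow\theta$ here and in (4.2) proves (4.1). $\square$

PROOF OF COROLLARY 1.7. We use the identity
$$M_q(t)=q\int_0^\infty R^{q-1}P_t(R)\,dR,$$
in which $R<1$ contributes at most $1$. Letting $T\to\infty$ in (1.4) gives $\mathbb E\sup_tP_t(R)\le C/R$. This proves the assertion for $q<1$.

For $q>1$, substitute $R=r\log^2t$. Theorem 1.5 and dominated convergence, justified by (1.4), give
$$\frac{\mathbb EM_q(t)}{\log^{2q-2}t}\to\frac q2\int_0^\infty r^{q-2}\,\mathbb E(\tau-\sigma^2r)^+\,dr=\frac{\mathbb E\tau^q}{2(q-1)\sigma^{2q-2}} .$$

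For $q=1$, the range $R>\log^2t$ contributes $O(1)$ by (1.4). On the range $1\le R\le\log^2t$, Theorem 1.5 gives
$$R\,\mathbb EP_t(R)=\tfrac16+O(R/\log^2t)+o(1),$$
where the last term tends to zero as $R\to\infty$, uniformly in $t$. Integrating against $dR/R$ yields $(\frac13+o(1))\log\log t$. $\square$

## APPENDIX: PAIRS OF BROWNIAN EXTREMA

We use the following facts from Neveu and Pitman [18] and Bovier and Faggionato [4]. The $b$-minima and $b$-maxima of $\omega$ alternate and form a stationary renewal process. The pieces of path between consecutive $b$-extrema are called *$b$-slopes*. Under the Palm measure, their heights and lengths form an i.i.d. sequence. The mean length is $b^2/\sigma^2$, and the height is $b+z$, where $z$ is exponential with mean $b$. Given $z$, the length has Laplace transform
$$\frac{\kappa b}{\sinh\kappa b}\exp\Big(\frac zb-z\kappa\coth\kappa b\Big),\qquad\kappa\doteq\frac{\sqrt{2\lambda}}\sigma. \tag{A.1}$$

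The intensity below is known from the renormalization approach to Sinai's walk [10]. We include its derivation.

LEMMA A.1. *Almost surely, the local extrema of $\omega$ split into pairs with the properties stated before Lemma 4.2. The pairs with height in $(b,b')$ and length greater than $1$ have intensity*
$$\int_b^{b'}\sigma^2a^{-3}\,\mathbb P(a^2\tau/\sigma^2>1)\,da .$$

PROOF. Let $r$ be a local minimum. On each side of $r$, follow $\omega$ until it first falls below $\omega(r)$, and record the maximum reached. Let $r'$ be the location of the smaller of the two maxima, and set $a\doteq\omega(r')-\omega(r)$. Then $r$ is a $b$-minimum exactly when $b\le a$. The same construction applied to $-\omega$ at $r'$ returns $r$ and $a$. This defines the pairs.

Every local extremum is the extremum over an interval with rational endpoints. The value of such an extremum has an atomless conditional law, given the path on any earlier interval, and likewise given the path on any later interval. It follows that extremal values are distinct, that different pairs have different heights, and that neither the heights nor (by scaling) the lengths take a prescribed value.

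Call a $b$-slope *short* if its height is at most $b+\delta$. A short slope with no short neighbor joins the two points of a pair. Conversely, a pair with height in $(b,b+\delta]$ is either joined by one short slope or spans several consecutive short slopes. Adjacent short slopes have intensity $O(\delta^2)$. As $z\downarrow0$, (A.1) converges to the Laplace transform of $b^2\tau/\sigma^2$. The pairs with height in $(b,b+\delta]$ and length greater than $1$ therefore have intensity
$$\frac{\sigma^2}{b^2}\cdot\frac\delta b\cdot\mathbb P(b^2\tau/\sigma^2>1)+o(\delta),$$
uniformly for $b$ in compact subsets of $(0,\infty)$. Summing over a fine partition of $(b,b')$ proves the lemma. $\square$
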